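\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{notation}[proposition]{Notation}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\anc}{\mathfrak a}

\begin{document}
\title{\Large An exact solution of the Fleming--Viot process with additive selection, and the root and height of its genealogy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the tree-valued Fleming--Viot process under additive selection of arbitrary strength, with arbitrarily many types. Suppose that $K$ types have distinct fitness values $c_a$ and frequencies $x_a$, and that mutation is absent or parent-independent. We show that the $K-1$ zeros of $z\mapsto\sum_a x_a/(z-c_a)$ move as independent one-dimensional diffusions, each run on its own clock.

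This has three consequences. First, without mutation we obtain the law of the type of the common ancestor in closed form, on any compact type space. In particular, Kimura's fixation formula extends from two alleles to any number of alleles. Second, again without mutation, the height of the genealogy is stochastically at most that of Kingman's coalescent, whatever the fitness distribution and the selection intensity. Third, with parent-independent mutation the generator belongs to a commuting family, and a complete set of eigenfunctions is obtained from a single ordinary differential equation.
\end{abstract}

\section{Introduction and background}
The Fleming--Viot diffusion describes the type frequencies in a large population of constant size. Its tree-valued version, constructed in \cite{GPW13,DGP12}, also records how the individuals are related. Depperschmidt, Greven and Pfaffelhuber \cite{DGP13} showed that near its leaves this tree resembles Kingman's coalescent at all times. For instance, about $2/\varepsilon$ balls of radius $\varepsilon$ are needed to cover it. Their results pass from the neutral to the selective case by absolute continuity. They therefore concern features which selection leaves untouched, and the effect of selection has to be sought in the large-scale structure of the tree.

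The simplest large-scale question is which individual becomes the ancestor of the whole population. For two alleles without mutation, the answer is Kimura's formula \cite{Kim62}: an allele of frequency $x$ and scaled advantage $s$ fixes with probability
\begin{equation}\label{eq:kimura}
\frac{1-e^{-2sx}}{1-e^{-2s}}.
\end{equation}
With three or more fitness values the alleles interfere with each other, as in the Hill--Robertson effect \cite{HR66} and in clonal interference \cite{GL98}. Here one has weak selection expansions \cite{LL09} and branching approximations for strong selection \cite{Bar95}, but we know of no exact formula. The results on the common ancestor under recurrent mutation in \cite{Fea02,Tay07} are for two fitness classes.

The next question is how long ago this ancestor lived. As recorded in \cite[Section~3.6]{DGP12}, additive selection is widely believed to shorten genealogies. For two types this is supported by the weak selection expansions of \cite{DGP12,HP20} and by the stochastic comparison of pairwise distances in \cite{Gri18}.

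A similar gap exists for the transition function. Kimura \cite{Kim55} expressed it through spheroidal functions for two alleles under selection. For more alleles, the known expansions involve the transition probabilities of a dual jump process \cite{BEG00} or an infinite linear system \cite{SWS13}.

\medskip
\textbf{Goals:} We address these three problems for any number of types and any selection intensity. The formula which replaces \eqref{eq:kimura} is the following. Let the alleles have frequencies $x_1,\dots,x_K$ and fitness values $c_1<\dots<c_K$, and let $\alpha>0$ be the selection intensity. Then
\begin{equation}\label{eq:main}
\PP(\text{allele $a$ fixes})=\frac{\prod_{j=1}^{K-1}\bigl(e^{2\alpha c_a}-e^{2\alpha u_j}\bigr)}{\prod_{b\ne a}\bigl(e^{2\alpha c_a}-e^{2\alpha c_b}\bigr)},
\end{equation}
where $u_1,\dots,u_{K-1}$ are the solutions of $\sum_b x_b/(u-c_b)=0$. We extend \eqref{eq:main} to general type spaces and use it to compare the height of the tree with that of Kingman's coalescent. Both results concern selection on the variation initially present, without mutation. The result on the transition function allows parent-independent mutation.

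\medskip
\textbf{Methods:} Everything rests on using the $u_j$ as coordinates. With the substitution $x_a=\xi_a^2$ they become the classical elliptic coordinates on the sphere. These are known to separate a hierarchy of potentials \cite{Woj85} and the Gaudin model \cite{Gau76,Skl89,Kuz92}, and our algebraic computations belong to that tradition. The same zeros appear in the Dixon--Anderson integral \cite{And91} and in the Markov--Krein correspondence \cite{Ker98}. What is new here, to our knowledge, is the observation that genetic drift, additive selection and parent-independent mutation separate simultaneously in these coordinates, together with its probabilistic consequences.

\medskip
\textbf{Outline:} Section~\ref{S:model} recalls the model, and Section~\ref{S:res} states Theorems~\ref{T1}--\ref{T4}. Section~\ref{S:prep} contains the basic computation and the proof of Theorem~\ref{T1}. The other theorems are proved in Sections~\ref{S:p2}--\ref{S:p4}.

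\section{The tree-valued Fleming--Viot process}\label{S:model}
We follow the conventions of \cite[Section~2]{DGP13} and recall only what is needed below.

\begin{notation}
For a probability measure $\zeta$ we write $\zeta(f)=\int f\,d\zeta$, and $\Cov_\zeta$, $\Var_\zeta$ for covariance and variance under $\zeta$. With independent standard exponential variables $S_2,S_3,\dots$, put
\[
\Theta_n:=\sum_{k=2}^n S_k\Big/\binom k2,\qquad n\in\{1,2,\dots,\infty\}.
\]
This is the height of Kingman's coalescent started with $n$ lines.
\end{notation}

\subsection{State space and dynamics}
Let $A$ be a compact metric space of types. A state is an equivalence class of triples $(U,r,\mu)$, where $(U,r)$ is a complete separable ultrametric space and $\mu$ is a probability measure on $U\times A$. The distance of two individuals is the time back to their most recent common ancestor.

Distances grow at unit speed, and each pair of sampled individuals resamples at rate one. Mutation has rate $\vartheta\ge0$ and kernel $\beta$. Selection is additive, with intensity $\alpha\ge0$ and a continuous fitness function $\chi:A\to[0,1]$. We write $X_t=(U_t,r_t,\mu_t)$ for the process, $\PP_\alpha$ for its law, and $\zeta_t$ for the marginal of $\mu_t$ on $A$. The initial state is deterministic and arbitrary.

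The following facts are from \cite{GPW13,DGP12}; see also \cite{EK93} for the measure-valued process.

\begin{proposition}[Known properties]\label{P:known}\mbox{}
\begin{enumerate}
\item The process $X$ is the unique solution of a martingale problem and is a Markov process with continuous paths. For bounded measurable $f$,
\[
\zeta_t(f)-\zeta_0(f)-\int_0^t\bigl(\vartheta\,\zeta_s(\beta f-f)+\alpha\Cov_{\zeta_s}(f,\chi)\bigr)ds
\]
is a continuous martingale with quadratic variation $\int_0^t\Var_{\zeta_s}(f)\,ds$.
\item If $\vartheta=0$, the density of $\PP_\alpha$ with respect to $\PP_0$ up to time $t$ is $Z_t(\chi)$, where
\[
Z_t(f):=\exp\Bigl(\alpha\bigl(\zeta_t(f)-\zeta_0(f)\bigr)-\frac{\alpha^2}2\int_0^t\Var_{\zeta_s}(f)\,ds\Bigr).
\]
\item If $\vartheta=\alpha=0$, a sample of size $n$ from $X_t$ is obtained by running Kingman's $n$-coalescent for time $t$ and attaching the remaining blocks to independent samples from $X_0$. Members of one block have equal types and distance at most $t$.
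\end{enumerate}
\end{proposition}

\begin{lemma}[The type of the common ancestor]\label{L:anc}
Let $\vartheta=0$. Under $\PP_0$ there is a random type $\anc$ such that, almost surely, $\zeta_t=\delta_\anc$ for all large $t$. For bounded measurable $f$,
\[
Z(f):=\exp\Bigl(\alpha\bigl(f(\anc)-\zeta_0(f)\bigr)-\frac{\alpha^2}2\int_0^\infty\Var_{\zeta_s}(f)\,ds\Bigr)
\]
is a bounded probability density, and $\PP_\alpha=Z(\chi)\,\PP_0$. In particular, $\anc$ is also defined $\PP_\alpha$-almost surely.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:known}.3, $\zeta_t$ is a point mass with probability at least $\PP(\Theta_\infty\le t)$, which tends to one. Point masses are absorbing by Proposition~\ref{P:known}.1. The exponential local martingale $Z_t(f)$ is bounded by $e^{2\alpha\|f\|_\infty}$ and converges to $Z(f)$. The claim now follows from Proposition~\ref{P:known}.2.
\end{proof}

\subsection{Finitely many types}
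By the \emph{$K$-allele model} we mean the following case. The type space is $\{1,\dots,K\}$ with $K\ge2$, and the values $c_a:=\chi(a)$ satisfy $c_1<\dots<c_K$. Mutation to type $b$ occurs at a rate $\theta_b\ge0$ which does not depend on the parent. We write $\theta=0$ if all these rates vanish.

The frequencies $x(t)$ form a diffusion on the simplex $\Sigma=\{x\in[0,1]^K:\sum_ax_a=1\}$. We start it in the relative interior $\Sigma^\circ$. With $\bar c:=\sum_ac_ax_a$ and $|\theta|:=\sum_a\theta_a$, its generator is
\[
L=\frac12\sum_{a,b}x_a(\delta_{ab}-x_b)\partial_a\partial_b+\sum_a\bigl(\theta_a-|\theta|x_a+\alpha x_a(c_a-\bar c)\bigr)\partial_a .
\]
Equivalently, $L=\sum_{a<b}L_{ab}$ with
\begin{equation}\label{eq:Lab}
L_{ab}:=\tfrac12x_ax_b(\partial_a-\partial_b)^2+\bigl(\theta_ax_b-\theta_bx_a+\alpha(c_a-c_b)x_ax_b\bigr)(\partial_a-\partial_b).
\end{equation}
We put $\Gamma(f,g):=L(fg)-fLg-gLf$.

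\section{Results}\label{S:res}

\subsection{Separation of the type frequencies}

\begin{definition}[Zeros and their speeds]
In the $K$-allele model let
\[
p(z):=\prod_a(z-c_a),\qquad G_x(z):=\sum_a\frac{x_a}{z-c_a},\qquad q_x(z):=p(z)G_x(z).
\]
The polynomial $q_x$ is monic of degree $K-1$. For $x\in\Sigma^\circ$, the function $G_x$ decreases strictly from $+\infty$ to $-\infty$ on each interval $(c_j,c_{j+1})$. Hence $q_x$ has exactly one zero $u_j=u_j(x)$ there. By continuity, the zeros lie in $[c_j,c_{j+1}]$ for all $x\in\Sigma$. On $\Sigma^\circ$ we define the \emph{speeds}
\begin{equation}\label{eq:m}
m_j(x):=\Bigl(\sum_a\frac{x_a}{(u_j-c_a)^2}\Bigr)^{-1}=-\frac{p(u_j)}{q_x'(u_j)} .
\end{equation}
Finally, let $b(z):=\sum_a\theta_a/(z-c_a)-\alpha$.
\end{definition}

\begin{theorem}[The zeros are independent diffusions]\label{T1}
In the $K$-allele model, $x\mapsto(u_1,\dots,u_{K-1})$ is a diffeomorphism from $\Sigma^\circ$ onto $\prod_j(c_j,c_{j+1})$. In these coordinates
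\begin{equation}\label{eq:sep}
L=\sum_{j=1}^{K-1}m_jD_j,\qquad D_j:=\frac12\frac{\partial^2}{\partial u_j^2}+b(u_j)\frac{\partial}{\partial u_j}.
\end{equation}
Let $\sigma$ be the first time at which some frequency vanishes. On an extension of the probability space there are independent diffusions $Y_1,\dots,Y_{K-1}$ with generator $\frac12\partial^2+b\,\partial$, where $Y_j$ starts at $u_j(x(0))$ and is stopped on leaving $(c_j,c_{j+1})$, such that
\[
u_j(x(t))=Y_j\Bigl(\int_0^tm_j(x(s))\,ds\Bigr),\qquad t<\sigma,\quad j=1,\dots,K-1.
\]
\end{theorem}

\begin{remark}[Interpretation]
If $\theta=0$, the $Y_j$ are Brownian motions with drift $-\alpha$. When a zero reaches $c_a$, allele $a$ is lost, the factor $z-c_a$ cancels from $q_x/p$, and the description restarts with the remaining alleles. Thus $K-1$ Brownian particles fill $K$ holes, and the hole left empty is the allele that fixes. The clocks are dependent, but the outcome of such a filling procedure does not depend on the order in which the particles move, as in the growth model of Diaconis and Fulton \cite{DF91}. This picture explains why a closed formula exists. It is not used in the proofs.
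\end{remark}

\subsection{The root of the tree}
For a probability measure $\zeta$ on $A$ and $c\in\mathbb R$, define
\begin{equation}\label{eq:v}
v(c,\zeta):=e^{\alpha(c-\zeta(\chi))}\prod_{k=1}^\infty\left|\int_A\frac{\zeta(da)}{1+i\alpha(c-\chi(a))/(\pi k)}\right|^2 .
\end{equation}
The $k$th integral has real part $1+O(k^{-2})$, which is strictly positive, and imaginary part $O(k^{-1})$. These estimates are uniform for bounded $c$ and $\chi$. So the product converges to a positive number, which depends continuously on $c$ and, in the supremum norm, on $\chi$. We also write
\[
\varphi(s):=\frac{2s}{1-e^{-2s}}=\frac{s\,e^s}{\sinh s},\qquad\varphi(0):=1.
\]
This is the derivative of \eqref{eq:kimura} at $x=0$.

\begin{theorem}[Law of the common ancestor]\label{T2}
Let $\vartheta=0$. For every compact type space, continuous fitness function, selection intensity and initial state,
\begin{equation}\label{eq:anclaw}
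\PP_\alpha(\anc\in da)=v(\chi(a),\zeta_0)\,\zeta_0(da).
\end{equation}
In the $K$-allele model,
\begin{equation}\label{eq:vfin}
v(c,x)=\frac{\prod_{b=1}^K\varphi(\alpha(c-c_b))}{\prod_{j=1}^{K-1}\varphi(\alpha(c-u_j))},
\end{equation}
and for $\alpha>0$ the fixation probabilities are given by \eqref{eq:main}.
\end{theorem}

\begin{example}[Two and three alleles]
Let $K=2$, $c=(0,1)$ and $x_2=x$. Then $u_1=1-x$, and \eqref{eq:main} is \eqref{eq:kimura} with $s=\alpha$. For $K=3$ and $c_1=0$, the zeros solve
\[
u^2-(c_2+c_3-\bar c)\,u+x_1c_2c_3=0 .
\]
For instance, take $c=(0,\frac12,1)$ and $x=(\frac{1-y}2,y,\frac{1-y}2)$. The middle allele then fixes with probability $\sinh^2(\alpha\sqrt y/2)/\sinh^2(\alpha/2)$.
\end{example}

The number $v(c,\zeta)$ is the fixation probability, per unit of initial frequency, of a rare allele of fitness $c$ in the background $\zeta$. In a uniform background with the same mean fitness it would equal $\varphi(\alpha(c-\zeta(\chi)))$. The next result says that interference always lowers this probability, and bounds the loss.

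\begin{proposition}[The cost of interference]\label{P:HR}
For all $c$, $\zeta$ and $\alpha$,
\[
e^{-\alpha^2\Var_\zeta(\chi)/3}\ \le\ \frac{v(c,\zeta)}{\varphi\bigl(\alpha(c-\zeta(\chi))\bigr)}\ \le\ 1 .
\]
\end{proposition}

\subsection{The height of the tree}
Let $R_t^n$ be the largest distance among $n$ individuals sampled independently from $\mu_t$. Its increasing limit $R_t^\infty$ is the height of the tree $X_t$. In the neutral model, the frequency of an allele conditioned to fix solves
\begin{equation}\label{eq:yhat}
d\hat y=(1-\hat y)\,dt+\sqrt{\hat y(1-\hat y)}\,dW .
\end{equation}

\begin{theorem}[Selection shortens the tree]\label{T3}
Let $\vartheta=0$ and $\alpha\ge0$.
\begin{enumerate}
\item Consider the $K$-allele model conditioned on $\anc=a$. It can be coupled with a solution of \eqref{eq:yhat}, started anywhere in $[0,x_a(0)]$, such that $x_a(t)\ge\hat y(t)$ for all $t$. In particular, the conditional fixation time of every allele is stochastically at most that of a neutral allele with the same initial frequency.
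\item For every compact type space, continuous fitness function and initial state, and for $0<s\le t$,
\[
\PP_\alpha(R^\infty_t>s)\le\PP(\Theta_\infty>s),\qquad
\PP_\alpha(R^n_t>s)\le\PP(\Theta_{n+1}>s),\quad n\ge2 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[Sharpness and scope]
The bound on the height is an equality if $\alpha=0$ and $s<t$. Part~1 covers the least fit allele as well as the fittest; for two alleles this is classical, see \cite{MK74} and \cite{Ewe04}. For finite samples we compare with $\Theta_{n+1}$, and we do not know whether $\Theta_n$ can be used instead. The theorem makes no claim about recurrent mutation, so it complements the two-type results of \cite{DGP12,Gri18,HP20} and does not contain them.
\end{remark}

\subsection{Parent-independent mutation: the spectrum}
Now suppose that all $\theta_a$ are positive. The $K$-allele model is then reversible with respect to Wright's distribution
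\[
\pi(dx)\propto e^{2\alpha\bar c}\prod_ax_a^{2\theta_a-1}\,dx .
\]
Define differential operators $H_0,\dots,H_{K-2}$ by
\begin{equation}\label{eq:H}
\sum_{l=0}^{K-2}z^lH_l:=\sum_{a<b}\Bigl(\prod_{d\ne a,b}(z-c_d)\Bigr)L_{ab}.
\end{equation}
Note that $H_{K-2}=L$. Let $\mathcal V$ be the set of real polynomials $V(z)=\sum_{l=0}^{K-2}V_lz^l$ for which
\begin{equation}\label{eq:ode}
p(z)\bigl(\tfrac12E''(z)+b(z)E'(z)\bigr)=V(z)E(z)
\end{equation}
has a non-zero entire solution.

\begin{theorem}[Complete separation of the spectrum]\label{T4}
Let all $\theta_a$ be positive. The operators $H_0,\dots,H_{K-2}$ commute. For $V\in\mathcal V$, the entire solution $E_V$ of \eqref{eq:ode} is unique up to a factor and can be chosen real on $\mathbb R$. The functions
\[
f_V(x):=\prod_{j=1}^{K-1}E_V(u_j(x)),\qquad V\in\mathcal V,
\]
are smooth on $\Sigma$, form an orthogonal basis of $L^2(\pi)$, and satisfy $H_lf_V=-V_lf_V$ for all $l$. In particular,
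\[
\EE_x[f_V(x(t))]=e^{-V_{K-2}\,t}f_V(x).
\]
\end{theorem}

For $\alpha=0$, \eqref{eq:ode} is the Heine--Stieltjes equation. For $K=2$ it is a confluent Heun equation, the counterpart with mutation of the spheroidal equation in \cite{Kim55}.

\subsection{Strategy of proofs}
One identity, Lemma~\ref{L:key}, expresses each $D_j$ through the $H_l$. Interpolation then gives \eqref{eq:sep}. Without mutation, $D_j$ annihilates $1$ and $e^{2\alpha u_j}$. This yields enough harmonic functions to identify all fixation probabilities. Conditioning on the ancestor is therefore an explicit change of measure, and Theorem~\ref{T3} reduces to the inequality $s\coth s\ge1$. General type spaces are reached through the bounded density of Lemma~\ref{L:anc}. For Theorem~\ref{T4} we diagonalize the $H_l$ simultaneously.

\section{Preparation: the generator in terms of the zeros}\label{S:prep}

\subsection{The coordinates}

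\begin{lemma}[Elementary properties]\label{L:coord}
The map $x\mapsto u$ is a diffeomorphism from $\Sigma^\circ$ onto $\prod_j(c_j,c_{j+1})$, with inverse
\begin{equation}\label{eq:inv}
x_a=\frac{\prod_j(c_a-u_j)}{\prod_{b\ne a}(c_a-c_b)} .
\end{equation}
Moreover,
\begin{equation}\label{eq:sums}
\sum_ac_a-\sum_ju_j=\bar c,\qquad\sum_ac_a^2-\sum_ju_j^2=\bar c^{\,2}+2\Var_x(\chi).
\end{equation}
For every entire function $E$, the map $x\mapsto\prod_jE(u_j(x))$ on $\Sigma$ is the restriction of an entire function.
\end{lemma}

\begin{proof}
Formula \eqref{eq:inv} gives the residue of $q_x/p$ at $c_a$. Conversely, for interlacing $u$ the numbers \eqref{eq:inv} are positive. They are the coefficients in the partial fraction expansion of $\prod_j(z-u_j)/p(z)$, so they sum to one. Both maps are smooth because the zeros are simple.

For \eqref{eq:sums}, compare the coefficients of $z^{-1}$ and $z^{-2}$ in
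\[
\log\bigl(zG_x(z)\bigr)=\sum_j\log(1-u_j/z)-\sum_a\log(1-c_a/z).
\]
Finally, $\prod_jE(u_j)=\det E(C_x)$, where $C_x$ is the companion matrix of $q_x$. Its entries are affine in $x$.
\end{proof}

\begin{lemma}[The basic identity]\label{L:key}
For smooth $f$ on $\Sigma^\circ$ and every $j$,
\begin{equation}\label{eq:key}
\sum_{l=0}^{K-2}u_j^l\,H_lf=-p(u_j)\,D_jf .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$ and $j$, and extend $f$ smoothly to a neighborhood of $x$ in $\mathbb R^K$. Write $f_a$ and $f_{ab}$ for its partial derivatives at $x$, and put
\[
y_a:=\frac{x_a}{u_j-c_a},\qquad\eta_a:=\frac{\theta_a}{u_j-c_a}.
\]
Since $u_j$ is a zero of $G_x$,
\begin{equation}\label{eq:y}
\sum_ay_a=0,\qquad\sum_ac_ay_a=u_j\sum_ay_a-\sum_ax_a=-1 .
\end{equation}
By \eqref{eq:inv}, $x_a$ is an affine function of $u_j$ with derivative $y_a$. Therefore
\[
\frac{\partial f}{\partial u_j}=\sum_ay_af_a,\qquad\frac{\partial^2f}{\partial u_j^2}=\sum_{a,b}y_ay_bf_{ab}.
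\]
By \eqref{eq:H}, the left hand side of \eqref{eq:key} equals
\[
p(u_j)\sum_{a<b}\frac{L_{ab}f}{(u_j-c_a)(u_j-c_b)}.
\]
We insert \eqref{eq:Lab} and use \eqref{eq:y}. Resampling, mutation and selection contribute the following three terms to the sum:
\begin{align*}
\frac12\sum_{a<b}y_ay_b(f_{aa}-2f_{ab}+f_{bb})
&=\frac12\Bigl(\sum_by_b\Bigr)\sum_ay_af_{aa}-\frac12\sum_{a,b}y_ay_bf_{ab}
=-\frac12\frac{\partial^2f}{\partial u_j^2},\\
\sum_{a<b}(\eta_ay_b-\eta_by_a)(f_a-f_b)
&=\sum_{a,b}\eta_ay_b(f_a-f_b)
=-\Bigl(\sum_a\eta_a\Bigr)\frac{\partial f}{\partial u_j},\\
\alpha\sum_{a<b}y_ay_b(c_a-c_b)(f_a-f_b)
&=\alpha\sum_{a,b}y_ay_b(c_a-c_b)f_a
=\alpha\frac{\partial f}{\partial u_j}.
\end{align*}
These add up to $-D_jf$.
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
For fixed $x$ and $f$, the polynomial $z\mapsto\sum_lz^lH_lf(x)$ has degree at most $K-2$, and its coefficient of $z^{K-2}$ is $Lf(x)$. Lemma~\ref{L:key} gives its values at the $K-1$ zeros of $q_x$. Lagrange interpolation and \eqref{eq:m} yield
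\[
Lf=\sum_j\frac{-p(u_j)D_jf}{q_x'(u_j)}=\sum_jm_jD_jf ,
\]
which is \eqref{eq:sep}. It follows that
\begin{equation}\label{eq:Gamma}
\Gamma(f,g)=\sum_jm_j\frac{\partial f}{\partial u_j}\frac{\partial g}{\partial u_j}.
\end{equation}

Let $\tau_j(t):=\int_0^tm_j(x(s))\,ds$. By It\^o's formula, the processes
\[
M_j(t):=u_j(x(t))-u_j(x(0))-\int_0^tb\bigl(u_j(x(s))\bigr)\,d\tau_j(s)
\]
are continuous local martingales on $[0,\sigma)$ with $[M_i,M_j]=\delta_{ij}\tau_j$. Since $m_j\le(c_K-c_1)^2$, they have limits at $\sigma$ if $\sigma<\infty$, and we keep them constant afterwards.

Knight's theorem \cite[Section~V.1]{RY99} states that continuous local martingales starting at zero, with vanishing mutual covariations, are time changes of independent Brownian motions on an extension of the probability space. Thus $M_j=B_j\circ\tau_j$ on $[0,\sigma)$ with independent $B_j$. After inverting the strictly increasing clock $\tau_j$, the $j$th zero solves $dY_j=b(Y_j)\,ds+dB_j$. The function $b$ is locally Lipschitz on $(c_j,c_{j+1})$, so up to its exit time this equation has a unique solution, which is a function of $B_j$. These solutions are independent. \qed

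\section{Proof of Theorem~\ref{T2} and Proposition~\ref{P:HR}}\label{S:p2}
Both statements are trivial for $\alpha=0$, so let $\alpha>0$.

\subsection{Proof of Theorem~\ref{T2}}
We proceed in three steps.
\begin{itemize}
\item \textbf{Step 1}: Fixation probabilities for $K$ alleles.
\item \textbf{Step 2}: Elimination of the zeros.
\item \textbf{Step 3}: General type spaces.
\end{itemize}

\noindent\emph{Step 1: Fixation probabilities for $K$ alleles.}
Let $h_a(x)$ be the right hand side of \eqref{eq:main}. It is smooth on all of $\Sigma$ by Lemma~\ref{L:coord}. As a function of $u_j$ it is a linear combination of $1$ and $e^{2\alpha u_j}$. Since $\theta=0$, we have $D_j=\frac12\partial_{u_j}^2-\alpha\,\partial_{u_j}$, and so $D_jh_a=0$ for every $j$. By \eqref{eq:sep}, $Lh_a=0$ on $\Sigma^\circ$, and by continuity on $\Sigma$. Hence $h_a(x(t))$ is a bounded martingale.

At the vertex $x_b=1$, the zeros of $q_x$ are the $c_d$ with $d\ne b$. There $h_a$ equals one if $a=b$ and zero otherwise. By Lemma~\ref{L:anc} the process is absorbed at the vertex $\anc$. Letting $t\to\infty$ gives $\PP_\alpha(\anc=a)=h_a(x(0))$.

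\medskip
\noindent\emph{Step 2: Elimination of the zeros.}
Evaluating $G_x=q_x/p$ at $z=c-i\pi k/\alpha$ gives
\[
\sum_b\frac{x_b}{1+i\alpha(c-c_b)/(\pi k)}=\frac{\prod_j\bigl(1+i\alpha(c-u_j)/(\pi k)\bigr)}{\prod_b\bigl(1+i\alpha(c-c_b)/(\pi k)\bigr)} .
\]
Take squared moduli and multiply over $k$, using $\prod_k(1+s^2/(\pi k)^2)=\sinh(s)/s$. By \eqref{eq:sums}, we also have $c-\bar c=\sum_b(c-c_b)-\sum_j(c-u_j)$. Together these turn \eqref{eq:v} into \eqref{eq:vfin}. Multiplying \eqref{eq:vfin} at $c=c_a$ by \eqref{eq:inv}, we find
\begin{equation}\label{eq:hv}
x_a\,v(c_a,x)=\frac{\prod_j\bigl(1-e^{-2\alpha(c_a-u_j)}\bigr)}{\prod_{b\ne a}\bigl(1-e^{-2\alpha(c_a-c_b)}\bigr)}=h_a(x).
\end{equation}
This proves \eqref{eq:anclaw} in the $K$-allele model.

\medskip
\noindent\emph{Step 3: General type spaces.}
Choose finite Borel partitions $\mathcal C_N$ of $A$ whose cells have maximal diameter tending to zero. Choose functions $\chi_N:A\to[0,1]$ which are constant on cells, take distinct values on distinct cells, and converge uniformly to $\chi$. Define
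\[
\PP^N:=Z(\chi_N)\,\PP_0 .
\]
The time integral in $Z(\chi_N)$ extends only up to the fixation time, which is finite. Hence
\begin{equation}\label{eq:Zconv}
Z(\chi_N)\longrightarrow Z(\chi)\qquad\text{boundedly and $\PP_0$-almost surely.}
\end{equation}

Cells of initial mass zero keep mass zero. By Girsanov's theorem, under $\PP^N$ the mass of a cell $C$ acquires the drift $\alpha\Cov_{\zeta_t}(1_C,\chi_N)$. So the masses of the remaining cells, ordered by fitness, form a $K$-allele model with $\theta=0$. It is absorbed at the cell which contains $\anc$. (If only one cell remains, the assertions below are trivial.)

Let $g$ be continuous on $A$, and let $g_N$ be constant on the cells of $\mathcal C_N$ with $g_N\to g$ uniformly. Write $v_N$ for \eqref{eq:v} with $\chi_N$ in place of $\chi$. Steps~1 and~2 give
\[
\EE_0\bigl[Z(\chi_N)\,g_N(\anc)\bigr]=\int g_N(a)\,v_N(\chi_N(a),\zeta_0)\,\zeta_0(da).
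\]
The left hand side tends to $\EE_\alpha[g(\anc)]$ by \eqref{eq:Zconv}. The right hand side tends to $\int g(a)v(\chi(a),\zeta_0)\,\zeta_0(da)$ by the continuity noted after \eqref{eq:v}. This proves \eqref{eq:anclaw}. \qed

\subsection{Proof of Proposition~\ref{P:HR}}
By the same approximation of $\chi$, it suffices to treat $x\in\Sigma^\circ$ in the $K$-allele model. Consider the vectors in $\mathbb R^K$ given by
\[
e_0(a):=\sqrt{x_a},\qquad e_j(a):=\frac{\sqrt{m_jx_a}}{u_j-c_a},\quad j=1,\dots,K-1 .
\]
They have norm one. They are orthogonal because $G_x(u_j)=0$ and, for $i\ne j$,
\[
\sum_a\frac{x_a}{(u_i-c_a)(u_j-c_a)}=\frac{G_x(u_j)-G_x(u_i)}{u_i-u_j}=0.
\]
So the $K\times K$ matrix $(e_j(a)^2)$ is doubly stochastic. Moreover, $\sum_ac_ae_0(a)^2=\bar c$ and $\sum_ac_ae_j(a)^2=u_j-m_jG_x(u_j)=u_j$. Jensen's inequality gives, for every convex $\psi$,
\begin{equation}\label{eq:jensen}
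\psi(\bar c)+\sum_j\psi(u_j)\le\sum_a\psi(c_a).
\end{equation}

Next,
\[
(\log\varphi)''(s)=\frac1{\sinh^2s}-\frac1{s^2}=-\sum_{k\ge1}\frac{2(\pi^2k^2-s^2)}{(\pi^2k^2+s^2)^2}.
\]
The first expression is negative, and the series is at least $-\sum_k2/(\pi k)^2=-1/3$. Put $\ell(u):=\log\varphi(\alpha(c-u))$. Then both $-\ell$ and $\ell(u)+\alpha^2u^2/6$ are convex. By \eqref{eq:vfin}, $\log v(c,x)=\sum_a\ell(c_a)-\sum_j\ell(u_j)$. Applying \eqref{eq:jensen} to the two convex functions and using \eqref{eq:sums}, we obtain
\[
\ell(\bar c)-\frac{\alpha^2}3\Var_x(\chi)\le\log v(c,x)\le\ell(\bar c),
\]
as claimed. \qed

\section{Proof of Theorem~\ref{T3}}\label{S:p3}
We proceed in four steps.
\begin{itemize}
\item \textbf{Step 1}: The drift of an allele conditioned to fix.
\item \textbf{Step 2}: Comparison with the neutral diffusion.
\item \textbf{Step 3}: The family of the common ancestor.
\item \textbf{Step 4}: From this family to genealogical distances.
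\end{itemize}

\noindent\emph{Step 1: The drift of an allele conditioned to fix.}
By Theorem~\ref{T2}, conditioning on $\anc=a$ is the change of measure with density process $h_a(x(t))/h_a(x(0))$, where $h_a=x_av(c_a,x)$. The function $1/\varphi$ is entire and positive on $\mathbb R$. So \eqref{eq:vfin} and Lemma~\ref{L:coord} show that $v(c_a,\cdot)$ is smooth and positive on $\Sigma$. By Girsanov's theorem, under the conditioned law $y(t):=x_a(t)$ satisfies
\[
dy=B(x(t))\,dt+\sqrt{y(1-y)}\,dW
\]
for a Brownian motion $W$, possibly on an extended space, where
\[
B:=Lx_a+\frac{\Gamma(x_a,h_a)}{h_a}=Lx_a+1-x_a+\Gamma\bigl(x_a,\log v(c_a,\cdot)\bigr).
\]
The last expression is continuous on $\Sigma$. We claim that
\begin{equation}\label{eq:B}
B(x)\ge1-x_a,\qquad x\in\Sigma .
\end{equation}

For $\alpha=0$ this is an equality. For $\alpha>0$ it suffices to consider $x\in\Sigma^\circ$. Put $s_j:=u_j-c_a$. By \eqref{eq:inv} and \eqref{eq:main},
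\[
\frac{\partial x_a}{\partial u_j}=\frac{x_a}{s_j},\qquad\frac{\partial^2x_a}{\partial u_j^2}=0,\qquad\frac{\partial\log h_a}{\partial u_j}=\alpha+\alpha\coth(\alpha s_j).
\]
Insert these in \eqref{eq:sep} and \eqref{eq:Gamma}. The term $Lx_a=-\alpha x_a\sum_jm_j/s_j$ cancels the contribution of the constant $\alpha$ in the last derivative. Since $s\coth s\ge1$ for real $s\ne0$, we get
\[
B=x_a\sum_j\frac{m_j}{s_j^2}\,\alpha s_j\coth(\alpha s_j)\ \ge\ x_a\sum_j\frac{m_j}{s_j^2}=\frac{\Gamma(x_a,x_a)}{x_a}=1-x_a .
\]

\medskip
\noindent\emph{Step 2: Comparison with the neutral diffusion.}
Let $\hat y$ be the strong solution of \eqref{eq:yhat} driven by the same $W$, with $\hat y(0)\le y(0)$, and put $\Delta:=\hat y-y$. The diffusion coefficient is H\"older continuous of order $1/2$ with constant one, so $d[\Delta]\le|\Delta|\,dt$. Consequently $\int_0^t1_{\{\Delta>0\}}\Delta^{-1}d[\Delta]<\infty$, which forces the local time of $\Delta$ at zero to vanish \cite[Section~IX.3]{RY99}. Tanaka's formula and \eqref{eq:B} give
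\[
\EE[\Delta(t)^+]=\EE\int_0^t1_{\{\Delta(s)>0\}}\bigl(1-\hat y(s)-B(x(s))\bigr)\,ds\le-\EE\int_0^t\Delta(s)^+\,ds\le0 .
\]
By continuity of paths, $y\ge\hat y$ at all times, almost surely. This proves part~1.

For later use, let $\hat y(0)=0$ and $w_n(s):=\EE[\hat y(s)^n]$. It\^o's formula gives
\[
w_n'=\binom{n+1}2(w_{n-1}-w_n),\qquad w_n(0)=0\quad(n\ge1),\qquad w_0\equiv1 .
\]
The distribution functions of $\Theta_{n+1}$ solve the same system. Hence
\begin{equation}\label{eq:mom}
\EE[\hat y(s)^n]=\PP(\Theta_{n+1}\le s).
\end{equation}

\medskip
\noindent\emph{Step 3: The family of the common ancestor.}
On a general type space let $F(s):=\zeta_s(\{\anc\})$. We show that
\begin{equation}\label{eq:F}
\EE_\alpha[F(s)^n]\ge\PP(\Theta_{n+1}\le s).
\end{equation}
Use $\mathcal C_N$, $\chi_N$ and $\PP^N$ from Section~\ref{S:p2}, and let $F_N(s)$ be the $\zeta_s$-mass of the cell containing $\anc$. Apply part~1 under $\PP^N$ with $\hat y(0)=0$, and average over the cell that fixes. By \eqref{eq:mom},
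\[
\EE_0\bigl[Z(\chi_N)F_N(s)^n\bigr]\ge\PP(\Theta_{n+1}\le s).
\]
The diameters of the cells tend to zero, so $F_N(s)\to F(s)$. Now \eqref{eq:F} follows from \eqref{eq:Zconv}.

\medskip
\noindent\emph{Step 4: From this family to genealogical distances.}
By the Markov property at time $t-s$, it suffices to treat $t=s$ with an arbitrary initial state. Replace the type space by $A\times[0,1]$ and $\mu_0$ by its product with Lebesgue measure, and let the fitness ignore the new coordinate. By uniqueness in the martingale problem, forgetting this coordinate gives back the original process. In particular, the law of the distances is unchanged.

Under $\PP_0$, two individuals sampled at time $s$ whose lines have not coalesced carry independent uniform labels, by Proposition~\ref{P:known}.3. Thus, almost surely, two sampled individuals with the same enlarged type have distance at most $s$. By absolute continuity this also holds under $\PP_\alpha$. Applying \eqref{eq:F} on the enlarged type space, we obtain
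\[
\PP_\alpha(R_s^n\le s)\ge\EE_\alpha[F(s)^n]\ge\PP(\Theta_{n+1}\le s).
\]
Since $R_s^n\uparrow R_s^\infty$ and $\Theta_n\uparrow\Theta_\infty$, the bound on the height follows as $n\to\infty$. \qed

\section{Proof of Theorem~\ref{T4}}\label{S:p4}
Throughout, $C^\infty(\Sigma)$ denotes the functions all of whose derivatives are continuous up to the boundary. We proceed in four steps.
\begin{itemize}
\item \textbf{Step 1}: The $H_l$ are symmetric and commute.
\item \textbf{Step 2}: There is a basis of smooth joint eigenfunctions.
\item \textbf{Step 3}: Joint eigenfunctions are products.
\item \textbf{Step 4}: Every $V\in\mathcal V$ occurs exactly once.
\end{itemize}

\noindent\emph{Step 1: The $H_l$ are symmetric and commute.}
Let $\rho$ be the density of $\pi$. Then
\[
L_{ab}f=\frac1{2\rho}(\partial_a-\partial_b)\bigl(\rho\,x_ax_b\,(\partial_a-\partial_b)f\bigr).
\]
Integrate by parts along segments on which only $x_a$ and $x_b$ vary. There are no boundary terms, because $\theta_a,\theta_b>0$. So each $L_{ab}$, and hence each $H_l$, is symmetric on $C^\infty(\Sigma)\subset L^2(\pi)$.

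Commutativity follows by a standard argument for separated variables; compare \cite{ER03}. Put $J_j:=-p(u_j)D_j$, so that $J_j=\sum_lu_j^lH_l$ by Lemma~\ref{L:key}. For $i\ne j$, the operator $J_i$ commutes with $J_j$ and with multiplication by $u_j$. Therefore
\[
J_iJ_j=\sum_lu_j^lJ_iH_l=\sum_{k,l}u_i^ku_j^lH_kH_l,\qquad\text{and so}\qquad\sum_{k,l}u_i^ku_j^l\,[H_k,H_l]f=0 .
\]
The last identity also holds for $i=j$, by antisymmetry. The Vandermonde matrix $(u_j^l)$ is invertible on $\Sigma^\circ$, so $[H_k,H_l]f=0$ there, and by continuity on $\Sigma$.

\medskip
\noindent\emph{Step 2: There is a basis of smooth joint eigenfunctions.}
Let $L_0$ and $\pi_0$ be $L$ and $\pi$ for $\alpha=0$. Since $L=L_0+\alpha\Gamma(\bar c,\cdot)$,
\[
e^{\alpha\bar c}L\bigl(e^{-\alpha\bar c}g\bigr)=L_0g-Qg,\qquad Q:=\alpha L_0\bar c+\frac{\alpha^2}2\Gamma(\bar c,\bar c).
\]
Here $Q$ is a polynomial of degree at most two. Multiplication by $e^{\alpha\bar c}$ is, up to a constant, unitary from $L^2(\pi)$ to $L^2(\pi_0)$.

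Let $\Pi_n$ be the orthogonal projection in $L^2(\pi_0)$ onto the polynomials of degree at most $n$ which are orthogonal to those of lower degree. The operator $L_0$ is symmetric and does not raise the degree. Inspecting top-degree terms shows that it acts on the range of $\Pi_n$ as multiplication by $-\binom n2-n|\theta|$. Thus its closure is self-adjoint with compact resolvent, and so is the bounded perturbation $L_0-Q$. The latter has an orthogonal basis of eigenfunctions, with finite multiplicities.

We show that each such eigenfunction $g$ is smooth. Let
\[
\mathcal D_k:=\Bigl\{g:\sum_nn^{2k}\|\Pi_ng\|_{L^2(\pi_0)}^2<\infty\Bigr\}.
\]
Multiplication by $Q$ preserves $\mathcal D_k$, because it is bounded and $\Pi_mQ\Pi_n=0$ for $|m-n|>2$. The eigenvalue equation therefore shows that $g\in\mathcal D_k$ implies $g\in\mathcal D_{k+2}$. So $\|\Pi_ng\|_{L^2(\pi_0)}$ decays faster than any power of $n$.

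For a polynomial $P$ of degree $n\ge1$ on a convex body, Markov's inequality \cite{Wil74} states that $\|\nabla P\|_\infty\le Cn^2\|P\|_\infty$. Hence $|P|\ge\|P\|_\infty/2$ on a ball in $\Sigma$ with radius of order $n^{-2}$. The $\pi_0$-mass of such a ball is bounded below by a constant times a fixed negative power of $n$. It follows that for each $k$ there are $C_k,\gamma_k$ with
\[
\|P\|_{C^k(\Sigma)}\le C_k\,n^{\gamma_k}\|P\|_{L^2(\pi_0)}.
\]
Thus $\sum_n\Pi_ng$ converges in every $C^k(\Sigma)$.

Consequently $L^2(\pi)$ has an orthogonal basis of eigenfunctions of $L$ in $C^\infty(\Sigma)$. By symmetry, every smooth solution of $Lf=-\lambda f$ lies in the finite-dimensional span of the basis elements with that eigenvalue. By Step~1, the $H_l$ preserve this span and act on it as commuting symmetric operators. Diagonalizing them simultaneously gives the required basis.

\medskip
\noindent\emph{Step 3: Joint eigenfunctions are products.}
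Let $f\in C^\infty(\Sigma)$ be non-zero with $H_lf=-V_lf$ for all $l$, and put $V(z):=\sum_lV_lz^l$. By Lemma~\ref{L:key},
\[
p(u_j)D_jf=V(u_j)f .
\]
So, as a function of $u_j$ with the other zeros fixed, $f$ solves \eqref{eq:ode} on $(c_j,c_{j+1})$. By \eqref{eq:inv}, this function and its derivative are bounded.

The point $c_a$ is a regular singular point of \eqref{eq:ode} with exponents $0$ and $1-2\theta_a$. As $\theta_a>0$, there is a solution $E^a$ which is holomorphic near $c_a$ and has $E^a(c_a)=1$. On each side of $c_a$, the Wronskian of two solutions is a constant multiple of
\[
e^{2\alpha z}\prod_b|z-c_b|^{-2\theta_b},
\]
which is unbounded at $c_a$. Hence a solution which stays bounded together with its derivative on one side of $c_a$ is a multiple of $E^a$ there.

It follows that on each interval $(c_j,c_{j+1})$ such solutions form a one-dimensional space. It is spanned by a function $E_j$, which is a non-zero multiple of $E^j$ near $c_j$ and of $E^{j+1}$ near $c_{j+1}$. Treating one variable at a time, we see that $f$ is a constant times $\prod_jE_j(u_j)$.

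Rescale the $E_j$ so that they agree at common endpoints. They then join to a solution $E$ which is holomorphic in a neighborhood of $[c_1,c_K]$. The equation has no other finite singular points, so $E$ extends to an entire function. Thus $V\in\mathcal V$, and $f$ is a multiple of $\prod_jE(u_j)$. The Wronskian argument also shows that the entire solution is unique up to a factor. It can be chosen real on $\mathbb R$, since the equation has real coefficients.

\medskip
\noindent\emph{Step 4: Every $V\in\mathcal V$ occurs exactly once.}
Let $V\in\mathcal V$. The function $f_V$ is non-zero, and it is smooth on $\Sigma$ by Lemma~\ref{L:coord}. Lemma~\ref{L:key} and \eqref{eq:ode} give
\[
\sum_lu_j^l\,(H_l+V_l)f_V=0\qquad\text{for all }j.
\]
Inverting the Vandermonde matrix yields $H_lf_V=-V_lf_V$. By symmetry of the $H_l$, the functions $f_V$ belonging to different $V$ are orthogonal. By Steps~2 and~3 they span a dense subspace of $L^2(\pi)$. The formula for $\EE_x[f_V(x(t))]$ follows from $H_{K-2}=L$ and It\^o's formula. \qed

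\end{document}
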